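# Locally finite and finitely based: the Burnside law with one more law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime $p$, the variety of all locally finite groups of exponent $p$ is defined by two laws, and that each nontrivial group in it has a nontrivial abelian normal subgroup. The key step is a proof of Zelmanov's conjecture that the adjoint algebra of an $n$-Engel Lie algebra of characteristic $p>n$ satisfies a polynomial identity.

## 0. Introduction

The restricted Burnside problem for prime exponents was settled by the following result.

**Kostrikin's theorem** [Kos59]. *For every prime $p$, the locally finite groups of exponent $p$ form a variety.*

A variety is *finitely based* if finitely many laws define it. For large $p$, the law $x^p=1$ does not define Kostrikin's variety, by the Novikov–Adian theorem. Whether finitely many laws suffice is an old question, and we know of no earlier answer for general $p$.

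The Burnside law also marks the boundary of the Khukhro–Makarenko theorem [KhM07]. That theorem transfers any multilinear commutator law from a finite-index subgroup to a characteristic finite-index subgroup. It fails for $x^p=1$ with large $p$ [KhKMM09]. Klyachko and Milentyeva [KlMi15] extended it from laws to properties, local finiteness among them. We go in the opposite direction: in exponent $p$, local finiteness is itself a single law.

**Finite-basis theorem.** *For every prime $p$, there are integers $D$ and $c$ such that a group of exponent $p$ is locally finite if and only if it satisfies the law*
$$[u^{y_1},\dots,u^{y_c}]=1,\qquad\text{where } u=[x_1,\dots,x_D].$$

In particular, *a group of exponent $p$ is locally finite as soon as its $(D+c)$-generator subgroups are finite*. Also, *every nontrivial locally finite group of exponent $p$ has a nontrivial abelian normal subgroup*.

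The proof goes through algebras. An *$n$-Engel pair* $(A,L)$ consists of a unital associative algebra $A$ and a Lie subalgebra $L$ generating it, such that $x^n=0$ and $(\operatorname{ad}x)^nL=0$ for all $x\in L$. The basic example is the *adjoint algebra* of an $n$-Engel Lie algebra, generated by the operators $\operatorname{ad}x$. Throughout, the characteristic is $p>n$, so both identities are equivalent to their linearisations.

**Main theorem.** *There is $N=N(n,p)$ such that, in every $n$-Engel pair,*
$$s_N:=\sum_{\sigma\in S_N}x_{\sigma1}\,r_1\,x_{\sigma2}\,r_2\cdots r_{N-1}\,x_{\sigma N}=0\qquad\text{for all }x_i\in L,\ r_i\in A.$$

It follows that $A$ satisfies a polynomial identity. For adjoint algebras this was conjectured by Zelmanov; see [DDT26].

The closest earlier results known to us concern small $n$. The ideal generated by one element is nilpotent in $5$-Engel Lie algebras of characteristic $p>3$ [VL24]. For $n=6$, $p=7$, the same holds for the elements $[a,b,b,b,b]$ [VL94]. In general one cannot hope for nilpotency of $L$ [Raz71].

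Our main external tool is the following fact, which also underlies Kostrikin's proof of his theorem.

**Abelian-ideal theorem** (Kostrikin [Kos90]; see also [VL25]). *A nonzero $n$-Engel Lie algebra of characteristic $p>n$ has a nonzero abelian ideal.*

Several devices below are borrowed. Sums of square-zero elements are used as in Zelmanov's work (e.g., [Zel17]). Differentiating a longest nonzero product is a relative of the Razmyslov–Zubrilin trick. The identity $s_N=0$ is modelled on Kemer's symmetric identity for associative PI-algebras [Kem93].

Sections 1–5 prove the main theorem. Sections 6 and 7 apply it to algebras and groups. The proof gives no explicit values of $N$, $D$, or $c$.

## 1. Two lemmas on symmetric groups

From now on, $k=\mathbb F_p$ and $h=n-1$.

**Lemma 1** (Latyshev [Lat72]). *Let vectors $v(a_1,\dots,a_N)$ be indexed by the orderings of $N$ symbols, and let $0\ne\alpha\in kS_m$. Suppose that $\sum_\sigma\alpha_\sigma v(\dots b_{\sigma1}\dots b_{\sigma m}\dots)=0$ for any $m$ positions, any distinct symbols $b_i$, and any filling of the other positions. Then these vectors span a space of dimension at most $(m-1)^{2N}$.*

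**Proof.** After renaming, the identity permutation occurs in $\alpha$. An ordering with a decreasing subsequence of length $m$ is then expressed through lexicographically smaller ones. Any other ordering splits into $m-1$ increasing subsequences. It is determined by the resulting colourings of the positions and of the symbols. ∎

**Lemma 2.** *For every $c$, there is $N$ such that $e_N=\sum_{\sigma\in S_N}\sigma$ annihilates all $kS_N$-modules of dimension at most $c^N$.*

**Proof.** Let $q$ be a power of $p$, let $N=(q-1)^2$, and let $\lambda$ be the square partition of $N$. Modulo $p$, the Specht module $S^\lambda$ has a trivial submodule [Jam78, Theorem 24.4]. By Brauer reciprocity and the hook formula, the projective cover $P$ of the trivial module has dimension at least $N!/(2q)^N$. This exceeds $c^N$ for large $q$.

Realise $P$ as a left ideal of $kS_N$; its socle is $ke_N$. If $e_Nv\neq0$, then $x\mapsto xv$ is injective on $P$. ∎

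## 2. A minimal counterexample and its points

### The algebra $R$

We work with multilinear associative polynomials over $k$ in an unlimited supply of *letters*. A *word* is a product of distinct letters, possibly empty. A *T-ideal* is a family of subspaces closed under renaming, multiplication on either side by a new letter, and replacement of a letter by a Lie monomial in new letters.

Let $E$ be the T-ideal generated by
$$\operatorname{Sym}_n=\sum_\sigma x_{\sigma1}\cdots x_{\sigma n}\qquad\text{and}\qquad\sum_\sigma[y,x_{\sigma1},\dots,x_{\sigma n}].$$
A product of $n$ Lie monomials equals $\operatorname{Sym}_n/n!$ plus products of fewer Lie monomials. Hence:

$(*)$ *Modulo $E$, every word is a linear combination of products of at most $h$ Lie monomials.*

Call a T-ideal *large* if, for some $N$, it contains $s_N$ for all words $r_i$ in further letters. We must prove that $E$ is large. Suppose it is not.

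By $(*)$, for T-ideals containing $E$ it suffices to test words of length at most $h$. So Zorn's lemma gives a maximal non-large T-ideal containing $E$. Let $R$ be the quotient by it. Every nonzero T-ideal of $R$ is large.

**Lemma 3.** (a) *If $a,b\in R$ are nonzero and involve different letters, then $arb\ne0$ for some word $r$.*

(b) *Every nonzero T-ideal $I$ of $R$ contains a nonzero Lie polynomial.*

**Proof.** (a) Otherwise the T-ideals generated by $a$ and $b$ have zero product. Both are large, and $s_{N+N'}$ is a sum of products $s_N\,r\,s_{N'}$. So the zero ideal is large, a contradiction.

(b) For some $N$, the ideal $I$ contains every element symmetrised over $N$ of its letters. If (b) fails, all such symmetrisations of Lie monomials vanish. By $(*)$, every word symmetrised over $hN$ letters then vanishes, so again the zero ideal is large. ∎

### Forms and polynomials

Take a second supply of symbols $\xi,\xi_1,\dots$, called *covectors*. A *form* is a linear combination of products of commuting factors
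$$\langle a_1,\xi_1\rangle\cdots\langle a_m,\xi_m\rangle,$$
linear in the *entries* $a_i\in R$. Each product uses the same letters and covectors, once each. We declare a form to be zero if it gives $0\in R$ when its products are replaced by
$$r_0a_{\pi1}r_1\cdots a_{\pi m}r_m,$$
for every $\pi\in S_m$ and all words $r_i$ in new letters.

Thus $\langle a,\xi\rangle$ can be identified with $a$. Equalities of forms survive replacing letters by Lie monomials, multiplying an entry by a letter, merging two entries into their product, and multiplying by another form. By Lemma 3(a), nonzero forms without common symbols have nonzero product. Declare products with a repeated symbol to be zero, and allow infinite sums of forms on distinct sets of symbols. We obtain a commutative ring.

A *tuple* is a finite list of distinct symbols. A *point* is a formal sum $Y=a_1+a_2+\cdots$ of infinitely many disjoint tuples of the same type. To substitute $Y$ for a tuple means to sum over the substitutions of all the $a_i$. A *polynomial* is obtained from a form by substituting points for some tuples; the same point may be used several times.

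The *variables* of a polynomial are its points and its remaining, *free*, symbols. Distinct variables share no symbols. A polynomial whose only covector is a free $\xi$ is called *$R$-valued* and is identified with its entry.

To *differentiate* in $Y$, replace $Y$ by $Y+a$ with a new free tuple $a$, and take the part linear in $a$. The Leibniz rule holds. Differentiating until $Y$ disappears gives the *linearisation* in $Y$. A polynomial vanishes if and only if its linearisation does. Consequently, equalities survive:

- differentiation;
- substitution of points for tuples, and identification of points;
- replacement of letters by Lie polynomials in letters and one-letter points;
- replacement of one-letter points by Lie polynomials in one-letter points.

Let $D$ be a set of points. A *$D$-copy* of $f$ is obtained by renaming all variables outside $D$ to new ones. We call $f$ *$D$-nil*, and write $f\in\mathfrak n_D$, if some product of $D$-copies of $f$ is zero. The word *nil* alone means that $D$ contains all points of $f$.

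The following facts are immediate from the definition.

- The set $\mathfrak n_D$ is closed under sums, multiples, and the above operations on variables outside $D$. It grows with $D$.
- A nonzero polynomial with no points in $D$ is not $D$-nil.
- Linearisation in a point outside $D$ both preserves and reflects membership in $\mathfrak n_D$.
- If $D\subseteq D'$ and a product of $D'$-copies of $f$ is $D$-nil, then $f\in\mathfrak n_{D'}$.
- An $R$-valued $a$ is $D$-nil exactly when, for some $N$, all products $a^{(1)}r_1a^{(2)}\cdots r_{N-1}a^{(N)}$ of $D$-copies and words vanish.

If $f\in\mathfrak n_D$, $Y\in D$, and $Y'$ is new, then every homogeneous component of $f(Y+Y')$ is $(D\cup\{Y'\})$-nil. Indeed, the lowest component is, and we can subtract it and repeat. Finally, a one-letter point $Y$ is **not** nil, because $Yr_1Y\cdots Y$ linearises to $s_N$.

**Lemma 4.** (a) *If $f,g$ share only points of $D$ and $fg\in\mathfrak n_D$, then $f$ or $g$ lies in $\mathfrak n_D$.*

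(b) *Let $D\subseteq D'$, and let $f,g$ share only points of $D'$. If $fg\in\mathfrak n_D$ and $g\notin\mathfrak n_{D'}$, then $f\in\mathfrak n_D$.*

(c) *Let $a$ be $R$-valued and let $a'$ be a $D$-copy of $a$. If $ara'\in\mathfrak n_D$ for all words $r$, then $a\in\mathfrak n_D$.*

**Proof.** (a) Replace each $Y\in D$ by $Y+Y'$. Let $F_i$ and $G_j$ be the components of $f$ and $g$ by degree in the new points. In this paragraph, copies keep the old and the new points, and "nil" is understood accordingly.

Each sum $\sum_{i+j=l}F_iG_j$ is nil. Multiply it by a copy $\tilde F_0$ of $F_0$. By induction on $l$, the product $\tilde F_0F_0G_l$ is nil, and hence so is $F_0G_l$. For the top $l$, this says that $f(Y)g(Y')$ is nil. These two factors have no common variables, so one of them is nil.

(b) Suppose that $G\hat f\in\mathfrak n_D$, where $G$ is a product of $D'$-copies of $g$. Differentiate in a point of $D'\setminus D$ and multiply by a $D'$-copy $\tilde G$ of $G$. Since $\tilde G\hat f\in\mathfrak n_D$, we get $\tilde GG\,\partial\hat f\in\mathfrak n_D$.

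Repeating this, we obtain $Gf^\flat\in\mathfrak n_D$. Here $f^\flat$ is the linearisation of $f$ in $D'\setminus D$, and $G$ is a product of $D'$-copies of $g$. As $G\notin\mathfrak n_D$, part (a) applies.

(c) By $(*)$, only finitely many words $r$ matter. So all sufficiently long products of copies of the elements $ara'$, separated by words, vanish. ∎

Let $f$ be linear in a free tuple $a$. We call $f$ *thin in $a$ over $D$* if $f(A)$ is $(D\cup\{A\})$-nil for a new point $A$. Let $f^{[N]}=f^{(1)}(a_1)\cdots f^{(N)}(a_N)$ be a product of $D$-copies. The group $S_N$ acts on it by permuting the $a_i$.

**Thinness lemma.** *The following conditions are equivalent:*

1. *$f$ is thin in $a$ over $D$;*
2. *for some $m$ and some $0\neq\alpha\in kS_m$, the polynomial $\sum\alpha_\sigma f^{(1)}(A_{\sigma1})\cdots f^{(m)}(A_{\sigma m})$ is $(D\cup\{A_1,\dots,A_m\})$-nil;*
3. *for some $c$ and all $N$, the module $kS_Nf^{[N]}$ has dimension at most $c^N$ modulo $\mathfrak n_D$.*

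*For $R$-valued $f$, it suffices in (2) that $\sum\alpha_\sigma f^{(1)}(A_{\sigma1})r_1\cdots r_{m-1}f^{(m)}(A_{\sigma m})$ be $(D\cup\{A_i\})$-nil for all words $r_i$.*

**Proof.** For (1)⇒(2), take $m=1$.

Assume (2), and linearise in the $A_i$ a vanishing product of $M$ copies. Arrange the $mM$ resulting tuples in $m$ rows, one for each $A_i$. Then $f^{[mM]}$ is annihilated by the product of the row symmetriser and a copy of $\alpha$ on each column. This element is nonzero, since the row and column groups intersect trivially. Lemma 1 gives (3).

Assume (3). By Lemma 2, $e_Nf^{[N]}\in\mathfrak n_D$ for some $N$. This is the linearisation of $f^{(1)}(A)\cdots f^{(N)}(A)$, which gives (1).

In the $R$-valued version, $(*)$ lets us choose one $M$ for all words. The same argument applies to $f^{(1)}(a_1)r_1\cdots r_{N-1}f^{(N)}(a_N)$ for any fixed words $r_i$. The resulting $N$ does not depend on these words. ∎

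## 3. General position

The first lemma says that a nil polynomial is, up to a factor, a sum of proper products.

**Decomposition lemma.** *Let $\Phi$ be $R$-valued with free letters exactly $e_1,\dots,e_m$. Suppose that $\Phi(E_1,\dots,E_m)$ is nil for new points $E_i$. Let $C$ be any set of points of $\Phi$. Then there is $\gamma\notin\mathfrak n_C$, depending only on points of $\Phi$ and on new points, such that*
$$\gamma\,\langle\Phi,\xi\rangle\equiv\sum_l\mu_l\lambda_l\pmod{\mathfrak n_C},$$
*where the free variables of each $\lambda_l$ form a nonempty subset of $\{e_1,\dots,e_m\}$.*

**Proof.** Put $f=\langle\Phi(E_1,\dots,E_m),\xi\rangle$. Take the longest product of copies of $f$, sharing all points, that is not $C$-nil. Replace its covectors by new points and call the result $\gamma$. Then $\gamma f\in\mathfrak n_C$. Differentiate once in each $E_i$; the $\lambda_l$ are the derivatives of $\gamma$. ∎

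The second lemma is a converse. Informally, it says that the $y_i$ can be chosen to kill all the $\lambda_l$ while remaining generic.

For a finite set $X$ of points and $\delta\in\mathbb Z_{\ge0}^X$, let $f_\delta$ be obtained by differentiating $f$ in each point of $X$ the number of times prescribed by $\delta$. The new free tuples are called *directions*. Multi-indices are ordered componentwise.

**General-position lemma.** *Let $C$ and $X$ be disjoint sets of points, and let $D=C\cup X$. Let $H$ have all its points in $D$ and be linear in free tuples $y_1,\dots,y_d$. Suppose that*
$$H\equiv\sum_l\mu_l\lambda_l\pmod{\mathfrak n_C},$$
*where the free variables of each $\lambda_l$ are exactly those of a nonempty set of the $y_i$. If $H_\varepsilon$ is nil for all $\varepsilon<\delta$, then $H_\delta(Y_1,\dots,Y_d)$ is nil for new points $Y_i$.*

**Proof.** We assume the congruence only modulo
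$$\mathfrak q=\{f: f_\varepsilon\in\mathfrak n_D\text{ for all }\varepsilon\le\delta\}\supseteq\mathfrak n_C,$$
and use induction on $d$. For $d=0$, we have $H\in\mathfrak q$, as required. Let $d>0$, and suppose that $H_\delta(Y_1,\dots,Y_d)$ is not nil.

Consider the pairs $(l,\varepsilon)$ such that $\varepsilon\le\delta$ and the only free tuple of $\lambda_l$ is $y_1$. Call such a pair *good* if $(\lambda_l)_{\varepsilon'}$ is nil for all $\varepsilon'\le\varepsilon$.

If all pairs are good, these $\lambda_l$ lie in $\mathfrak q$ and can be omitted. Substitute $Y_1$ for $y_1$ and add $Y_1$ to $C$. The induction hypothesis gives a contradiction. It therefore suffices to increase the number of good pairs while keeping all our assumptions.

Take a pair $(l,\varepsilon)$ that is not good, with $\varepsilon$ minimal, and put $\rho=(\lambda_l)_\varepsilon$. The polynomial $\rho$ is thin in each direction. Indeed, substituting a new point for a direction gives a component of a lower derivative with one point shifted, and that derivative is nil.

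The copies of different directions are permuted by commuting actions of $S_N$. By the thinness lemma, all these actions together generate from $\rho^{[N]}$ a space of dimension at most $c^N$ modulo $\mathfrak n_D$, for some $c$. Permuting the copies of $y_1$ has the same effect as applying the inverse permutation to the copies of all directions. Hence $\rho$ is thin in $y_1$.

Let $B$ be a new point of the type of $y_1$. Let $\omega(B)$ be the longest product of $(D\cup\{B\})$-copies of $\rho(B)$ that is not $D$-nil. For $F$ linear in $y_1$, put
$$F'=\text{the linearisation in }B\text{ of }\ \omega(B)\,F|_{y_1=B}.$$
Collect the linearising tuples and the free variables of $\omega$ into one tuple $y_1'$.

The operation $F\mapsto F'$ preserves $\mathfrak q$ and commutes with multiplication by polynomials not containing $y_1$. So $H'$ has a decomposition of the required kind, with $y_1'$ in place of $y_1$ and with $\lambda_j'$ in place of each $\lambda_j$ containing $y_1$.

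If all derivatives of $F$ below a multi-index $\zeta$ are nil, the same holds for $F'$, and $(F')_\zeta\equiv(F_\zeta)'$ modulo $\mathfrak n_D$. So good pairs stay good. The pair $(l,\varepsilon)$ becomes good, since $\omega(B)\rho(B)\in\mathfrak n_D$.

It remains to check the non-nil assumption. Put $G=H_\delta(y_1,Y_2,\dots,Y_d)$ and $D'=D\cup\{Y_2,\dots,Y_d\}$. Suppose that $G'$ is thin in $y_1'$ over $D'$. Then $e_mG'^{[m]}\in\mathfrak n_{D'}$ for some $m$. This element is the linearisation of
$$\omega^{(1)}(B_1)\cdots\omega^{(m)}(B_m)\cdot\sum_{\sigma\in S_m}G^{(1)}(B_{\sigma1})\cdots G^{(m)}(B_{\sigma m}).$$
The product of the $\omega^{(i)}(B_i)$ is not $D'$-nil, by Lemma 4(a). By Lemma 4(b), the sum is $(D'\cup\{B_i\})$-nil. The thinness lemma now says that $G$ is thin in $y_1$, contrary to our assumption. ∎

## 4. No zero divisors

Let $\mathcal N$ consist of the elements of $R$ that become nil when their letters are replaced by distinct points. This is a T-ideal, and it contains no letter.

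**Product lemma.** *If $\varphi',\varphi\notin\mathcal N$ have positive degrees and involve different letters, then $\varphi'\varphi\notin\mathcal N$.*

**Proof.** Suppose that $\varphi'\varphi\in\mathcal N$. Reserve the letters $y=(y_1,\dots,y_d)$ of $\varphi$ and further letters $z_1,z_2,\dots$.

Call a polynomial $H$ containing $\xi$ *linked* if $\gamma H=\sum\mu_l\lambda_l$ for some nonzero $\gamma$ having no variables in common with $H$, where each $\lambda_l$ contains some $y_i$ but contains neither $\xi$ nor any $z_i$.

Let $\mathcal A_j$ be the set of polynomials $a$ containing $\xi$ and no reserved letters such that
$$a\,z_1\cdots z_i\,\varphi(y)\quad\text{is linked for all } i\le j.$$
Here the entry at $\xi$ is being multiplied.

The set $\mathcal A_j$ is closed under sums, multiples, differentiation, substitutions for letters, and left multiplication of the entry. It is also closed under cancelling a nonzero factor that contains no $\xi$ and shares no variables with the rest.

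It is closed under right multiplication by a letter $x$ as well. Indeed, moving $x$ to the right end of $a\,x\,z_1\cdots z_i\varphi(y)$ gives $a\,z_1\cdots z_i\varphi(y)\,x$, plus terms in which one $z_l$ or $y_l$ is replaced by its commutator with $x$. All these terms are linked. In particular, $\mathcal A_j\cap R$ is a T-ideal.

*Step 1: $\mathcal A_0\cap R\ne0$.* Replace the letters of $\varphi'$ by points, forming a set $D$, and call the result $\psi$. Apply the decomposition lemma to $\psi\varphi(y)$ with $C=\varnothing$. It gives $\gamma\ne0$ with $\gamma\langle\psi,\xi\rangle\in\mathcal A_0$.

Choose a minimal $\delta\in\mathbb Z^D_{\ge0}$ with $\gamma_\delta\notin\mathfrak n_D$. It exists because the linearisation of $\gamma$ in $D$ is not $D$-nil. Differentiating, we see that, modulo $\mathcal A_0$, the polynomial $\gamma_\delta\langle\psi,\xi\rangle$ is a sum of terms with $D$-nil factors $\gamma_\varepsilon$, $\varepsilon<\delta$.

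Multiply $M$ $D$-copies of this congruence, joining the entries at $\xi$ by words. For large $M$ the right-hand side vanishes. Thus
$$g\,\langle\psi r_1\psi\cdots r_{M-1}\psi,\xi\rangle\in\mathcal A_0\qquad\text{with }g\notin\mathfrak n_D.$$
Since $\psi$ is not nil, we can choose the words so that the entry is nonzero. The differentiation argument of Lemma 4(b) replaces the entry by its linearisation and $g$ by a product of $D$-copies of $g$. This product is nonzero and can be cancelled.

*Step 2: if $\mathcal A_j\cap R\ne0$, then $\mathcal A_{j+1}\cap R\ne0$.* Let $K$ be the set of Lie polynomials in $\mathcal A_j\cap R$. It is nonzero by Lemma 3(b) and is closed under commutation with letters. Let $m$ be minimal such that $\operatorname{Sym}_m$ vanishes on $K$; then $2\le m\le n$.

Choose $v_1,\dots,v_{m-1}\in K$ with $b=\operatorname{Sym}_{m-1}(v_1,\dots,v_{m-1})\ne0$. As $RK=KR$, Lemma 3(a) gives $v\in K$ with $bv\ne0$. We have
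$$\operatorname{Sym}_m\bigl(v_1,\dots,v_{m-1},[v,z_1,\dots,z_{j+1}]\bigr)\,\varphi(y)=0.$$
Expand this expression. Apart from $bv\,z_1\cdots z_{j+1}\varphi(y)$, every term ends with $v_l\varphi(y)$, or with $v$ followed by at most $j$ letters $z_i$ and then $\varphi(y)$. All these other terms are linked. Hence $bv\in\mathcal A_{j+1}$.

*Step 3: the contradiction.* The T-ideal $\mathcal A_h\cap R$ is nonzero, and therefore large. So, for some $M$ and all words $r_i$, the set $\mathcal A_h$ contains
$$a=\sum_{\sigma\in S_M}\varphi(Z_{\sigma1},Y_2,\dots,Y_d)\,r_1\cdots r_{M-1}\,\varphi(Z_{\sigma M},Y_2,\dots,Y_d),$$
where the $Z_i$ and $Y_i$ are points. Since $\varphi\notin\mathcal N$, the thinness lemma lets us choose the words so that $a$ is not nil.

Replace the letters of these words by new points. Let $\bar a$ be a minimal non-nil derivative of the result in these new points only.

Choose one $\gamma$ witnessing that $a\,z_1\cdots z_i\varphi(y)$ is linked for all $i\le h$. Replace its free variables by points, and let $\bar\gamma$ be a minimal non-nil derivative of it. The general-position lemma with $C=\varnothing$ shows that
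$$\bar\gamma\cdot\langle\bar a\,z_1\cdots z_i\,\varphi(Y^*),\xi\rangle$$
is nil for new points $Y^*$. By Lemma 4(a) and $(*)$, the element $\bar a\,r\,\varphi(Y^*)$ is nil for every word $r$.

Each term of $\bar a$ has a factor $\varphi(Z_l,Y_2,\dots,Y_d)$. Specialising $Y^*$ to these tuples of points, we see that $\bar a\,r\,\bar a'$ is nil for every word $r$, where $\bar a'$ is a copy of $\bar a$. By Lemma 4(c), $\bar a$ is nil, a contradiction. ∎

## 5. Proof of the main theorem

We need one more lemma. It uses Martindale's theorem [Mar69]: *if $\sum a_irb_i=0$ for all $r$ in a prime ring, then $\sum a_i\otimes b_i=0$ in the tensor square of its central closure over the extended centroid.*

**Separation lemma.** *Let $V$ be a finite set of one-letter points. For $S\subseteq V$, let $a_S$ and $b_S$ be multilinear $R$-valued polynomials whose variables are $S$ and $V\setminus S$, respectively. If $\sum_Sa_Srb_S$ is nil for all words $r$, then so is each $a_Srb_S$.*

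**Proof.** It suffices to show that, for each $Z\in V$, the partial sum $F(Z;r)=\sum_{S\ni Z}a_S(Z)rb_S$ is nil. Let $q$ be the number of terms in the whole sum, put $m=q^2+1$, and take new points $Z_1,\dots,Z_m$.

Consider $R$-valued polynomials in $V\cup\{Z_1,\dots,Z_m\}$ with free letters $x_1,\dots,x_t$, for all $t\ge0$. They span a ring $\mathcal R$, graded by $t$, in which multiplication shifts the letters of the second factor.

A polynomial is nil if and only if it lies in all prime ideals of $\mathcal R$. One direction is clear. For the other, let $a$ be non-nil. Take a graded ideal, closed under permuting and substituting letters, that is maximal subject to containing no power of the ideal generated by $a$. It exists by $(*)$ and Zorn's lemma. The argument of Lemma 3(a) shows that it is graded prime, and hence prime.

In any prime quotient of $\mathcal R$, Martindale's theorem gives
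$$\sum_{S\ni Z}a_S(Z_l)\otimes b_S=-\sum_{S\not\ni Z}a_S\otimes b_S(Z_l).$$
This tensor lies in $\operatorname{span}\{a_S:S\not\ni Z\}\otimes\operatorname{span}\{b_S:S\ni Z\}$. That space does not depend on $l$ and has dimension less than $m$. Therefore
$$\sum_{\sigma\in S_m}\operatorname{sgn}(\sigma)\,F(Z_{\sigma1};r^{(1)})\,r_1\cdots r_{m-1}\,F(Z_{\sigma m};r^{(m)})$$
vanishes in every prime quotient, for copies $r^{(i)}$ of $r$ and any words $r_i$. So it is nil. By the thinness lemma, $F(Z;r)$ is nil. ∎

**Proof of the main theorem.** Let $Q$ be the algebra spanned by the $(R/\mathcal N)$-valued polynomials in one-letter points without free letters. Let $L_0$ be the Lie algebra generated by these points. Then $(Q,L_0)$ is an $n$-Engel pair, and $L_0\ne0$.

By the abelian-ideal theorem, $L_0$ has an abelian ideal $B\neq0$. We have $B^n=0$ and $QB=BQ$, so $QB$ is a nonzero nilpotent ideal. Hence $fQf=0$ for some nonzero $f\in QB$. Passing to its lexicographically leading component, we may assume that $f$ is homogeneous.

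Let $\varphi\in R\setminus\mathcal N$ represent the linearisation of $f$. Linearising $fQf=0$ gives
$$\tau(r):=\sum_S\varphi(y_S)\,r\,\varphi(y_{V\setminus S})\in\mathcal N\quad\text{for all words }r\text{ in other letters}.\tag{1}$$
Here $V$ is a set of $2\deg\varphi$ letters, and $S$ runs over a nonempty family of halves of $V$.

Let $\Theta=\tau_{h+1}\circ\dots\circ\tau_1$, where the $\tau_i$ are copies of $\tau$ on disjoint sets $V_i$ of letters.

**Claim.** *Let $w$ be $R$-valued, with at most $h$ free letters. Suppose that $w$ becomes nil whenever a nonempty set of these letters is replaced by new points. Then $\Theta(w)$ becomes nil when the letters of $\Theta$ are replaced by new points.*

Let $C$ be the set of points of $w$; in our application they are one-letter points. Replace the free letters of $w$ by new points $X_l$. Write the result $w(X)$ as a sum of products $g\,u_1\cdots u_t$, where $t\le h$, the factor $g$ depends only on $C$, and each $u_j$ is a Lie monomial containing some $X_l$.

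In $\Theta(w(X))$, move all the $u_j$ to the right end. In each resulting term, at most $h$ letters $y$ of $\Theta$ have been replaced by commutators $[u_j,\dots,[u_{j'},y]]$. So some set $V_i$ is untouched.

Fix the pattern of replacements and the subsets $S$ in the other $\tau_j$, and sum over the subsets $S$ of $V_i$. This writes $\Theta(w(X))$ as a sum of expressions $v\,\tau_i(r)\,v'$. Before the replacements, $\tau_i(r)$ depends only on $C$ and on letters of $\Theta$. By (1), it becomes nil when these letters are replaced by points.

Apply the decomposition lemma to each such $\tau_i(r)$, and then make the replacements. Let $\gamma$ be the product of the resulting factors, taken with disjoint sets of new points. By Lemma 4(a), $\gamma\notin\mathfrak n_C$. We obtain
$$H:=\gamma\,\langle\Theta(w(X)),\xi\rangle\equiv\sum\mu_l\lambda_l\pmod{\mathfrak n_C},$$
where the free variables of each $\lambda_l$ form a nonempty set of letters of $\Theta$.

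Let $\bar\gamma$ be a minimal non-nil derivative of $\gamma$ in its points outside $C$. Let $\delta$ prescribe this derivative together with one differentiation in each $X_l$. Then $H_\delta=\bar\gamma\langle\Theta(w),\xi\rangle$. All lower derivatives of $H$ are nil, by the choice of $\bar\gamma$ and the assumption on $w$. The general-position lemma and Lemma 4(a) prove the claim.

Now take $r=z_1\cdots z_i$ with $i\le h$. Let $\Theta^s$ be the composite of $s$ copies of $\Theta$ on disjoint letters. By the claim and induction on $s$, the element $\Theta^s(r)$ is nil whenever all letters of $\Theta^s$ are replaced by distinct points, fewer than $s$ of the $z_l$ are left free, and the other $z_l$ are replaced by distinct points.

For $s=h+1$, all the $z_l$ may be left free. By $(*)$, $\Theta^{h+1}(r)$, with points in place of the letters of $\Theta^{h+1}$, is nil for every word $r$.

Apply the separation lemma to this sum, and then take $r$ empty. We find that a product of copies of $\varphi$ on disjoint letters lies in $\mathcal N$. This contradicts the product lemma. ∎

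## 6. Algebras: Zelmanov's conjecture

**Identity theorem.** *Let $(A,L)$ be an $n$-Engel pair. Then $A$ satisfies a polynomial identity depending only on $n$ and $p$. If $A$ is generated by $d$ elements of $L$, then $\dim A\le C^d$, where $C=C(n,p)$.*

**Proof.** By the main theorem and Lemma 1, the words in any $m$ given letters span, modulo $E$, a space of dimension at most $c^m$, where $c=c(n,p)$.

By $(*)$, a multilinear polynomial of degree $t$ is an identity of $A$ if it falls into $E$ whenever its variables are replaced by disjoint words of lengths at most $h$. This imposes at most $(h+1)^tc^{ht}$ linear conditions on $t!$ coefficients. For large $t$ there is a nonzero solution.

For the dimension bound, we use the Belov–Kharitonov form of Shirshov's lemma [BKh12]: *for $q\ge t$, there is $C_0=C_0(t,q)$ such that every string of length greater than $C_0d$ over $d$ symbols contains either a $q$th power or a substring $u_1\cdots u_t$ with $u_1\succ\dots\succ u_t$.* Take $q>\max(t,n)$.

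A string of the second kind is a combination of lexicographically smaller strings of the same length, by the identity just found. A $q$th power contains $u^n$ for some Lyndon–Shirshov string $u$. This $u$ is the leading term of a Lie monomial $[u]$, and $[u]^n=0$. So the string is again reducible.

Hence all products of more than $C_0d$ generators vanish. In degree $m\le C_0d$, there are at most $2^{m+d}$ multidegrees, and each spans a space of dimension at most $c^m$. Summing gives the bound. ∎

## 7. Groups: two laws

**Proof of the finite-basis theorem.** Let $F$ be the free group of Kostrikin's variety on generators $x_1,x_2,\dots$, and let $F_d=\langle x_1,\dots,x_d\rangle$. Each $F_d$ is a finite $p$-group and a retract of $F$, so $F$ is residually nilpotent. Put $n=p-1$ and
$$A=kF\big/\bigl((g-1)^{n}:g\in F\bigr).$$
Let $A_d$ be the image of $kF_d$ in $A$, and let $I_d$ be its augmentation ideal, which is nilpotent.

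*The algebra $A$ satisfies a polynomial identity.* The graded algebra $\bigoplus_i I_d^i/I_d^{i+1}$ is generated by a homomorphic image $L$ of the associated Lie ring of $F_d$. That Lie ring satisfies the linearised $n$-Engel identity (see [VL93]).

For $g_1,\dots,g_n\in F_d$, put $g_S=\prod_{i\in S}g_i$. Then
$$0=\sum_{S\subseteq\{1,\dots,n\}}(-1)^{n-|S|}(g_S-1)^n=\operatorname{Sym}_n(g_1-1,\dots,g_n-1)+\cdots,$$
where the omitted monomials are longer and involve every $g_i-1$. Taking the $g_i$ in terms of the lower central series, we see that $\operatorname{Sym}_n$ vanishes on $L$.

So the graded algebra and $L$ form an $n$-Engel pair, and $\dim A_d\le C^d$ by the identity theorem. Choose $D$ with $D!>C^D$. The products $x_{\sigma1}\cdots x_{\sigma D}$ are then linearly dependent in $A$. Applying endomorphisms of $F$ and linearity, we obtain a multilinear identity of $A$ of degree $D$.

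*The ideal generated by $T^D$, where $T=I_D$, is nilpotent.* This is a classical argument of Amitsur and Levitzki (see [Row80]). For $q>D$, put $U_i=T^{q-i}AT^i$, where $1\le i\le D$. Every product of these spaces in a non-increasing order lies in $AT^qA$, that is, every product except $U_1\cdots U_D$. By the identity, so does
$$U_1\cdots U_D=(T^{q-1}A)^DT^D.$$
Hence $(AT^{q-1}A)^{D+1}\subseteq AT^qA$. As $T$ is nilpotent, downward induction on $q$ shows that $J=AT^DA$ satisfies $J^s=0$ for some $s$.

*The law holds in $F$.* Let $M$ be the normal closure of $u=[x_1,\dots,x_D]$. Then $g-1\in J$ for all $g\in M$.

For any normal subgroup $W$ of $F$, the group $W/[W,W]$ is an $A$-module under conjugation. Indeed, the equalities $(gw)^p=g^p=1$ show that it is annihilated by $1+g+\dots+g^{p-1}=(g-1)^{p-1}$. Therefore
$$[W,\underbrace{M,\dots,M}_{s}]\subseteq[W,W].$$
Taking $W=\gamma_{s+1}(M)$ gives $\gamma_{2s+1}(M)\subseteq\gamma_{2s+2}(M)$. Since $F$ is residually nilpotent, $\gamma_{2s+1}(M)=1$. So the required law, with $c=2s+1$, holds in $F$ and hence in every locally finite group of exponent $p$.

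*The law implies local finiteness.* Let $G$ be a group of exponent $p$ satisfying it. The normal closure of each commutator of weight $D$ is nilpotent. By Fitting's theorem, $\gamma_D(G)$ is locally nilpotent, and so locally finite. The nilpotent quotient $G/\gamma_D(G)$ is locally finite too. By Schmidt's theorem on extensions, $G$ is locally finite. ∎

The two consequences stated in the introduction follow. The law involves only $D+c$ variables. A nontrivial group satisfying it is either nilpotent or contains a nontrivial commutator of weight $D$. In the second case, the centre of the normal closure of that commutator is a nontrivial abelian normal subgroup.

Finally, we return to large characteristic subgroups. Let $\operatorname{Fit}G$ denote the subgroup generated by all nilpotent normal subgroups of $G$.

**Corollary.** *If a group $G$ has a locally finite subgroup of exponent $p$ and finite index $m$, then $G$ has a characteristic subgroup $H$, of index bounded in terms of $m$ and $p$, with $\gamma_D(H)\subseteq\operatorname{Fit}G$.*

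**Proof.** Let $W$ be the normal core of the given subgroup. The normal closure in $W$ of a commutator of weight $D$ in elements of $W$ is nilpotent and has finitely many conjugates in $G$. By Fitting's theorem, $\gamma_D(W)\subseteq\operatorname{Fit}G$. Now apply the Khukhro–Makarenko theorem, with its bound on the index, to $G/\operatorname{Fit}G$. ∎

Whether such a group $G$ must have a characteristic finite-index subgroup of exponent $p$ is not decided here.
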